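# Extension of positive currents with Hölder control, and Hölder continuity of singular Kähler–Einstein potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a smooth or log terminal subvariety of a compact Kähler manifold $(X,\omega)$. We show that every $\omega$-psh function on $V$ has an $\omega$-psh extension obeying uniform two-sided estimates. The extension preserves Hölder continuity and logarithmic poles. The same holds on an arbitrary subvariety for potentials whose exponential is Hölder. For submanifolds, the modulus of continuity can be preserved up to a constant. The main step is a regularity theorem for envelopes on log terminal spaces. It also proves the conjecture of Guedj, Guenancia and Zeriahi that singular Kähler–Einstein potentials are Hölder continuous.

## 1. Introduction

### Known results

Let $(X,\omega)$ be a connected compact Kähler manifold and $V\subsetneq X$ a nonempty analytic subset.

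Coman, Guedj and Zeriahi proved that every $\varphi\in PSH(V,\omega)$ extends to some $\Phi\in PSH(X,\omega)$ when $[\omega]$ is a Hodge class, and later when it is a real Néron–Severi class [CGZ1, CGZ2]. For arbitrary Kähler classes, Collins and Tosatti [CT] extended Kähler currents with analytic singularities from submanifolds. Darvas, Reboulet, Witt Nyström, Xia and Zhang [DRWXZ] allowed Kähler currents with $e^\varphi$ Hölder, and showed that analytic singularities can be preserved.

In 2026 Ning, Pang, Sun, Wang and Zhou [NPSWZ] proved that every $\omega$-psh function on a submanifold extends. The current title of their preprint also announces the case of reduced complex spaces. We therefore regard the bare existence of an extension as known for every $V$. Their construction for submanifolds deliberately gives up uniformity, and provides no modulus of continuity for $\Phi$ and no lower bound for its Lelong numbers. This paper supplies such estimates.

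### Conventions

We write $dd^c=i\partial\bar\partial$. Psh functions on a complex space are local restrictions of ambient psh functions, and may be $-\infty$ on some components. The local potentials of a Kähler form differ locally by real parts of holomorphic functions.

The distance $d$ on a compact space is locally bi-Lipschitz to the Euclidean distance of local embeddings, and has diameter at most $1$. We put $d_V=d(\cdot,V)$.

A compact space $V$ is *klt* if it is normal and $(V,\Delta)$ is Kawamata log terminal for some effective $\mathbb Q$-divisor $\Delta$. Manifolds are klt. For $\varphi$ on $V$ put
$$Q(x,r)=\sup\{e^{\varphi(x')}: x'\in V,\ d(x,x')\le r\}.$$

### New results

**Theorem A.** *Let $\varphi\in PSH(V,\omega)$ with $\sup\varphi=0$. Assume that either*

*(a) $V$ is klt and $\varphi$ is arbitrary, or*

*(b) $V$ is arbitrary and $e^\varphi$ is Hölder continuous.*

*Then there is $\Phi\in PSH(X,\omega)$, finite off $V$, with $\Phi|_V=\varphi$ and such that, for $x\notin V$,*
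$$Q\big(x,2d_V(x)\big)\le e^{\Phi(x)}\le Q\big(x,4d_V(x)^{\varepsilon}\big)+C\,d_V(x)^{\varepsilon},\tag{1}$$
$$|\Phi(x)-\Phi(x')|\le d(x,x')^{\varepsilon}\quad\text{if } d(x,x')\le (d_V(x)/2)^{1/\varepsilon}.\tag{2}$$
*In case (a) the constants $\varepsilon,C>0$ depend only on $(X,\omega,d,V)$. In case (b) they also depend on the Hölder exponent and norm of $e^\varphi$.*

The following consequences are checked at the end of §5.

1. If $e^\varphi$ has modulus of continuity $\varpi$, then $e^\Phi$ has modulus $\varpi(Cr^{\varepsilon^2})+Cr^{\varepsilon^2}$. In particular, Hölder $\omega$-psh functions on any subvariety have Hölder $\omega$-psh extensions.
2. If $p\in V$ and $\varphi\le\nu\log d(\cdot,p)+O(1)$ with $\nu>0$, then $\Phi\le\varepsilon\min(\nu,1)\log d(\cdot,p)+O(1)$.
3. Kähler currents extend to Kähler currents satisfying (1) and (2).

The theorem of [CT] is a special case of both (a) and (b). For continuous potentials on submanifolds we can avoid all loss of exponent.

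**Theorem B.** *Let $V$ be a submanifold. Let $\varphi\in PSH(V,\omega)$ have a concave modulus of continuity $\varpi$, with $\varpi(r)\ge r$ on $[0,1]$. Then $\varphi$ has an $\omega$-psh extension with modulus $C\varpi$, where $C$ depends only on $(X,\omega,d,V)$ and $\operatorname{osc}\varphi$. Thus $C^{0,\alpha}$ potentials have $C^{0,\alpha}$ extensions for every $0<\alpha\le1$.*

Theorem A rests on an intrinsic result. Let $(W,\omega)$ be a connected compact Kähler space. A *weight* is a Hölder function $\gamma:W\to[0,1/2]$, $\gamma\not\equiv0$, with $\log\gamma\in PSH(W,\omega/2)$. For $B\ge1$, a function $h$ is *$B$-temperate* if it is upper semicontinuous, $\log\gamma\le h\le0$, and
$$|h(x)-h(x')|\le\delta\quad\text{whenever } 0<\delta\le\gamma(x)\text{ and } d(x,x')\le\delta^B .$$
Let $P(h)$ be the largest $\omega$-psh function below $h$.

**Theorem C.** *If $W$ is klt and $h$ is $B$-temperate, then $P(h)$ is $N$-temperate, with $N$ depending only on $(W,\omega,d,\gamma,B)$. In particular, taking $\gamma$ constant, envelopes of Hölder functions are Hölder.*

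**Corollary D.** *Let $(V,\omega)$ be a connected compact klt Kähler space of dimension $n$, and let $\varphi\in PSH(V,\omega)$ be bounded. Suppose that, on a log resolution, $(\omega+dd^c\varphi)^n$ has an $L^p$ density for some $p>1$. Then $\varphi$ is Hölder continuous on $V$. In particular, the singular Kähler–Einstein potentials of klt pairs are Hölder continuous.*

This proves Conjecture 4.10 of [GGZ2]. Hölder continuity was known on manifolds [Ko], on the regular locus [DD+], for quotient singularities (see [GGZ2]), and for smoothable projective varieties [GKSS]. For continuity at the singular points see [GGZ1, CC].

We do not obtain explicit exponents. We also do not know whether Theorems A(a) and C hold beyond klt singularities.

The idea for Theorem C is to compare $P(h)$ with the envelope in a nearby Kähler class on a resolution. The difference controls the scale on which both envelopes are regular. We show that it is comparable at all points of a fibre. The klt condition then bounds it, through Bergman kernels on $W$. The argument builds on the Kiselman–Demailly transform as used in [DD+], the comparison of charts in [BK], and Demailly's gluing of Bergman kernels [D92].

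## 2. Tools

A function $G(x,t)$ with $t$ real is called $\alpha$-psh if $G(x,\operatorname{Re}\zeta)$ is $\alpha$-psh in $(x,\zeta)$. Here the form $\alpha$ is pulled back from the first factor.

**Gluing** [R, D92]. Let $(\Omega_i)$ be a finite open cover of a manifold. Let $0\le\chi_i\le1$ be smooth and supported in $\Omega_i$, with $dd^c\chi_i\ge-\alpha'$. Suppose the interiors of the sets $\{\chi_i=1\}$ cover. If $v_i\in PSH(\Omega_i,\alpha)$ and $v_i\le v_j+\eta$ on all overlaps, then
$$v=\max_i(v_i+\eta\chi_i)$$
is $(\alpha+\eta\alpha')$-psh, and $v_i\le v\le v_i+2\eta$ on $\Omega_i$. Indeed, near $\partial\Omega_i$ the $i$-th term can be omitted.

**Minimum principle** [Ki]. If $\alpha$ is closed and $G(x,t)$ is $\alpha$-psh for $t<t_0$, then $\inf_tG$ is $\alpha$-psh.

Recall also that for $v$ psh in $\mathbb C^n$, the function $\max_{|y'-y|\le e^t}v(y')$ is psh in $(y,t)$, and convex and nondecreasing in $t$. It therefore stays psh when $t$ is replaced by a psh function.

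**Poles** [DP, Lemma 2.1]. For a nonempty analytic set $Z\subsetneq X$ there is $\psi_Z=c\log|\mathbf s|\in PSH(X,\omega/2)$ with $c>0$. Here $\mathbf s$ is a smooth vector-valued function whose norm is locally comparable to that of generators of the ideal of $Z$. By the Łojasiewicz inequality, after scaling $\mathbf s$,
$$C\log d_Z-C\le\psi_Z\le c\log d_Z-1.\tag{3}$$

**Subanalytic geometry.** *Definable* means globally subanalytic. We use the following standard facts; see [DM].

- Definability is preserved by first-order definitions.
- A definable set is a finite union of connected real-analytic cells on which a given definable function is continuous. The number of cells is bounded in definable families.
- $\dim(\bar A\setminus A)<\dim A$, and definable functions of one variable are polynomially bounded.

We also need two uniform statements.

**(S1)** Let $g(x,t)>0$ be definable and nondecreasing in $t\in(0,1]$. Then $g(x,t)\ge t^N/J(x)$ for some $N$ and some finite definable function $J$. Indeed, only finitely many exponents occur in the asymptotics of $g(x,\cdot)$ at $0$ [DM, §4], so we may take $J(x)=\sup_t t^N/g(x,t)$.

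**(S2)** Let $g(x,y)\ge0$ be definable. The set of $x$ where $\int g(x,y)\,dy$ is finite is definable. On it, the integral is a polynomial in positive definable functions and their logarithms [CLR, Théorème 1]. In particular it is bounded there by a definable function.

**Lemma 1.** *Let $A$ be compact and definable, let $J:A\to[1,\infty)$ be definable, and let $a\ge1$. There is $N$ such that for all small $\delta$ and all $y\in A$ there are $\lambda\in[\delta^N,\delta]$ and $y'\in A$ with $|y-y'|\le\lambda^a$ and $J(y')\le1/\lambda$.*

*Proof.* We use induction on $\dim A$. Let $A'$ be the set of points near which $J$ is unbounded. It is compact and definable. It lies in the frontiers of cells on which $J$ is continuous, so $\dim A'<\dim A$. If $A'=\emptyset$, take $y'=y$ and $\lambda=\delta$.

Otherwise there is $p\ge1$ such that $J\le s^{-p}$ on $\{d(\cdot,A')\ge s\}$ for small $s$. Let $N'$ be given by induction for $A'$ and $a+1$, and put $s=\delta^{N'(a+1)}$. If $d(y,A')\ge s$, take $y'=y$ and $\lambda=s^p$. If not, use the pair $(\lambda,y')$ attached to a nearest point of $A'$. Then $|y-y'|\le2\lambda^{a+1}\le\lambda^a$. ∎

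## 3. Proof of Theorem C

Let $n=\dim W\ge1$. Constants in this section never depend on $h$ or on the small parameter $\lambda$.

### 3.1. The resolution and two $L^2$ lemmas

Let $\pi:Y\to W$ be a log resolution of the klt pair $(W,\Delta)$, obtained by blow-ups. Put $\theta=\pi^*\omega$ and $Y_x=\pi^{-1}(x)$. By normality the fibres are connected and $PSH(Y,\theta)=\pi^*PSH(W,\omega)$. We identify functions on $W$ with their pull-backs.

Embed $Y$ real-analytically in a Euclidean space and use the induced distance. The Łojasiewicz inequality for $Y\times_WY\subset Y\times Y$ gives $k_0$ with the following property.

**(Ł)** If $d(\pi y,\pi y')\le r$, then $y$ and $y'$ lie within $Cr^{1/k_0}$ of two points of a common fibre.

There are an effective divisor $E$ with $-E$ $\pi$-ample, a smooth metric on $\mathcal O(E)$ with curvature $\Theta$, and a rational $c_0>0$, such that $\omega_Y=\theta-c_0\Theta$ is Kähler. Put $\psi_E=c_0\log|s_E|^2$, normalized so that $\psi_E\le0$. Then $dd^c\psi_E\ge\omega_Y-\theta$.

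Write $K_Y=\pi^*(K_W+\Delta)+\sum a_jD_j$. Since all $a_j>-1$, we can fix a rational $\beta>0$ such that both measures
$$\mu=\prod|s_{D_j}|^{2a_j}\,\omega_Y^n,\qquad \mu'=e^{-\beta\psi_E}\mu$$
are finite.

There is $q_0$ such that, for small $t$ and holomorphic $f$,
$$|f(y)|^2\le Ct^{-q_0}\int_{B_Y(y,t)}|f|^2d\mu.\tag{4}$$
To see this, use normal crossing coordinates. Average over the tori centred at $y$ whose radii satisfy $r_j\le t/C$ and $|r_j-|y_j||\ge t/(4C)$. On these tori all coordinates have modulus at least $t/(4C)$, so the density of $\mu$ is bounded below by a power of $t$.

Choose finitely many local embeddings $z$ of $W$ as closed subsets of balls $\{|z|<4\}$. Let $U_i''\Subset U_i'\Subset U_i$ be the parts where $|z|<1,2,3$, and put $\tilde U_i=\pi^{-1}(U_i)$. We arrange that the $U_i''$ cover $W$. We also arrange that on each chart $\omega=dd^c\rho_i$ and a multiple of $K_W+\Delta$ is trivial.

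Taking $f=1$ in (4) shows that $|z-x|^{-q_0}$ is not $\mu$-integrable near $Y_x$, for any $x\in U_i$.

We use the Hörmander–Demailly theorem [D82] in the following form. On a weakly pseudoconvex manifold with Kähler form $\omega'$, let a line bundle have a singular metric of curvature at least $\omega'$. Then every $\bar\partial$-closed $L^2$ $(n,1)$-form $\alpha$ with values in this bundle equals $\bar\partial g$ for some $g$ with $\|g\|\le\|\alpha\|$.

**Lemma 2.** *Let $\Psi$ be psh on $\tilde U_i$, and let $\xi(z)$ be smooth and strictly psh. Let $\chi\in C_c^\infty(U_i)$ satisfy $i\partial\chi\wedge\bar\partial\chi\le L\,dd^c\xi$, and let $f$ be holomorphic near $\operatorname{supp}\chi$. Then there is $F\in\mathcal O(U_i)$ with*
$$\int_{\tilde U_i}|F-\chi f|^2e^{-\Psi-\xi}d\mu\le CL\int_{\operatorname{supp}d\chi}|f|^2e^{-\Psi-\xi}d\mu .$$

*Proof.* Assume the right side is finite. Remove from $U_i$ the nowhere dense zero set of a holomorphic function that vanishes on $\operatorname{supp}\Delta$ and on the image of the exceptional set. This leaves a Stein manifold $U^\circ$.

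On $U^\circ$ the measure $\mu$ is uniformly comparable to the volume form given by the trivialization of a multiple of $K_W+\Delta$. That volume form is a flat metric on $-K_{U^\circ}$. Solve $\bar\partial g=f\bar\partial\chi$ for forms with values in $-K_{U^\circ}$, using the weight $\Psi+\xi$ and $\omega'=dd^c\xi$. Put $F=\chi f-g$.

Since $\Delta\ge0$, the function $F$ is locally $L^2$ on the regular part of $U_i$, and so is holomorphic there. By normality it extends to $U_i$. ∎

**Lemma 3.** *There is a $\pi$-globally generated line bundle $\mathcal A$ on $Y$, with a smooth metric, that has the following property. For $\phi\in PSH(\tilde U_i,\omega_Y)$ and $y\in\pi^{-1}(U_i')$ there is $\sigma\in H^0(\tilde U_i,\mathcal A)$ with*
$$|\sigma(y)|^2=e^{\phi(y)},\qquad \int_{\tilde U_i}|\sigma|^2e^{-\phi}\omega_Y^n\le C.$$

*Proof.* Choose functions $\ell_y=2n\log d(\cdot,y)+O(1)$ on $Y$ with $dd^c\ell_y\ge-C\omega_Y$, uniformly in $y$. Take $\mathcal A=\mathcal O(-kE)$, with $k$ so large that $\mathcal A$ is $\pi$-globally generated and
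$$(k/c_0)\omega_Y+\operatorname{Ric}\omega_Y+dd^c\ell_y\ge2\omega_Y.$$
After multiplication by the bounded factor $e^{-k\rho_i/c_0}$, the metric of $\mathcal A$ has curvature $(k/c_0)\omega_Y$ on $\tilde U_i$.

The Ohsawa–Takegoshi theorem [OT], applied to extension from a point, gives the required section on a coordinate ball of fixed size about $y$. Cut it off, and solve $\bar\partial$ on the weakly pseudoconvex manifold $\tilde U_i$ with weight $\phi+\ell_y$. The correction has bounded norm and vanishes at $y$. ∎

### 3.2. Tame points

Fix $i$. For $x\in\overline{U_i''}$ put $I_q(x)=\int_{\tilde U_i}|z-x|^{-q}d\mu'$.

**Lemma 4.** *There is $N_0$ such that for each rational $\kappa\in(0,1)$ there is a definable function $J:\overline{U_i''}\to[1,\infty)$ with the following properties. If $J(x)\le1/\lambda$ and $0<t\le1$, then:*

*(T1) every $y\in\tilde U_i$ with $|\pi(y)-x|<\lambda t^{N_0}$ satisfies $d(y,Y_x)<t$;*

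*(T2) if $y,y'$ lie in one irreducible component of $Y_x$ and $\sigma\in H^0(\tilde U_i,\mathcal A)$, then $\lambda t^{N_0}|\sigma(y')|\le\sup_{Y_x\cap B_Y(y,t)}|\sigma|$;*

*(T3) there is $q\in[0,q_0]$ with $I_q(x)\le1/\lambda$ and $I_{q+\kappa}(x)=\infty$.*

We call such a point $x$ *$\lambda$-tame*.

*Proof.* We find a function for each property and take their maximum.

For (T1), apply (S1) to $\min\big(1,\inf\{|\pi(y)-x|:y\in\tilde U_i,\ d(y,Y_x)\ge t\}\big)$. This is positive because $\pi$ is proper.

For (T2), let $\sigma_0,\dots,\sigma_M$ generate the coherent sheaf $\pi_*\mathcal A$ near $\overline{U_i}$, and let $\mathcal S$ be their linear span. On $Y_x$ every section of $\mathcal A$ over $\tilde U_i$ agrees with an element of $\mathcal S$, so it suffices to treat $\sigma\in\mathcal S$. We may use the comparable metric with $\sum|\sigma_j|^2=1$, which is definable.

For $y,y'\in Y_x$, write $y\to y'$ if every $\sigma\in\mathcal S$ that vanishes on a neighbourhood of $y$ in $Y_x$ also vanishes at $y'$. This relation is definable. It holds whenever $y$ and $y'$ lie in one component. Let $g(x,t)$ be the largest $g\le1$ such that
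$$g\,|\sigma(y')|\le\sup_{Y_x\cap B_Y(y,t)}|\sigma|\qquad\text{for all }\sigma\in\mathcal S\text{ and all }y\to y'\text{ in }Y_x .$$
By (S1) it suffices to show that $g(x,t)>0$.

Fix $x$ and $t$. Let $Z(y)$ be the union of the components of $Y_x$ through $y$. It takes finitely many values and determines the set $\{y':y\to y'\}$. Comparing seminorms on the finite-dimensional space $\mathcal S$ gives $|\sigma(y')|\le C_x\sup_{Z(y)}|\sigma|$ whenever $y\to y'$.

Next cover each component $Z$ by finitely many balls $B'$ of radius $t/2$ centred on $Z$. By the identity principle, the seminorms $\sup_Z|\sigma|$ and $\sup_{Z\cap B'}|\sigma|$ have the same kernel, so they are comparable. Each ball $B_Y(y,t)$ with $y\in Z$ contains some $B'$. Hence $g(x,t)>0$.

For (T3), note that $I_0(x)<\infty$ by the klt condition, while $I_{q_0}(x)=\infty$. Let $q$ be the largest multiple of $\kappa$ with $I_q(x)<\infty$. In coordinate polydiscs, the density of $\mu'$ is comparable to a product of rational powers of moduli of holomorphic functions. So (S2) bounds each of the finitely many relevant $I_q$, where it is finite, by a definable function. ∎

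The number of irreducible components of $Y_x$ is bounded independently of $x$. Indeed, each connected real-analytic cell of $Y_x$ lies in one component.

### 3.3. The scale of regularity

Let $\lambda>0$ be small and put $\Lambda=\log(1/\lambda)$. Let $u=P(h)$, and let $v$ be the largest $(\theta+\lambda\omega_Y)$-psh function on $Y$ below $h$. Then $\log\gamma\le u\le v\le0$. On $\{\gamma>0\}$ put
$$\tau=\Lambda+\frac{v-u}{\lambda}\in[\Lambda,\infty).$$

**Lemma 5.** *There are a constant $A\ge1$ and a function $w\in PSH(Y,\theta+A\lambda\omega_Y)$ with $w\le h$, such that the following holds. If $\gamma(y)\ge\lambda$ and $d(y,y')\le e^{-A\tau(y)}$, then*
$$v(y')\le u(y)+A\lambda\tau(y),\qquad w(y')\ge v(y)-A\lambda.\tag{5}$$

*Proof.* Cover $Y$ by finitely many sets $Y_j'\Subset Y_j$, with $Y_j$ relatively compact in a coordinate ball. On these balls choose uniformly Lipschitz potentials $g_j$ of $\theta+\lambda\omega_Y$, and fixed potentials $g_j^0\le0$ of $\theta$.

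Put $R_j=(\lambda\gamma e^{g_j^0})^{B+1}$, so that $\log R_j$ is psh. For $y\in Y_j$ define
$$M_j(y,r)=\max_{|y'-y|\le r}(v+g_j)(y')-g_j(y),\qquad v_j(y)=\inf_{0<s<1}\big[M_j(y,sR_j(y))-\lambda\log s\big].$$
By the minimum principle, $v_j$ is $(\theta+\lambda\omega_Y)$-psh. Temperateness with $\delta=\lambda\gamma(y)$ gives $v_j\le h+C\lambda$. This also holds where $\gamma=0$, since $v_j=v$ there.

Coordinate changes are bi-Lipschitz and the $R_j$ are mutually comparable. Hence on overlaps
$$M_j(y,sR_j(y)/C)\le M_l(y,sR_l(y))+C\lambda,$$
and so $v_j\le v_l+C\lambda$. Gluing and subtracting $C\lambda$, we get $w\in PSH(\theta+A_0\lambda\omega_Y)$, for a constant $A_0>1$, with $v_j-C\lambda\le w\le h$.

The function $(1-1/A_0)u+w/A_0$ is a competitor for $v$. Therefore $w-u\le A_0(v-u)$ on $\{\gamma>0\}$.

Now let $y\in Y_j'$ with $\gamma(y)\ge\lambda$, and write $\tau=\tau(y)$. By the above, there is $s\in(0,1)$ such that $r=sR_j(y)$ satisfies
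$$M_j(y,r)-\lambda\log s\le u(y)+C_1\lambda\tau .$$
Since $M_j(y,r)\ge v(y)\ge u(y)$, we get $s\ge e^{-C_1\tau}$. Hence $e^{-C\tau}\le r\le\lambda$. We also get $M_j(y,r)\le u(y)+C_1\lambda\tau$, which gives the first inequality in (5).

Put $r'=\frac r2e^{-C_2\tau}$ with $C_2\ge C_1$ large, and let $|y'-y|\le r'$. Then
$$M_j(y',r/2)-M_j(y',r')\le M_j(y,r)-v(y)\le\lambda\log\frac{r/2}{r'}.$$
By convexity, $M_j(y',s'r')\ge M_j(y',r')+\lambda\log s'$ for all $0<s'<1$.

Since $\gamma$ is Hölder, for $C_2$ large we have $\gamma(y')\ge\lambda/2$ and $R_j(y')\ge r'$. Therefore
$$v_j(y')\ge M_j(y',r')\ge v(y)-C\lambda .$$
This gives the second inequality in (5). ∎

### 3.4. The key estimate

**Proposition 6.** *For a suitable fixed $\kappa$, the following holds. If $x\in\overline{U_i''}$ is $\lambda$-tame and $\gamma(x)\ge\lambda$, then $\tau\le C\Lambda$ on $Y_x$.*

*Proof.* Let $\tau_-$ and $\tau_+$ be the infimum and supremum of $\tau$ on $Y_x$. Both are finite. Until $\kappa$ is chosen at the end, the constants are independent of $\kappa$.

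**Step 1: $\tau_+\le C\tau_-$.** The function
$$\phi=\Lambda+\big(v+\rho_i-u(x)-\rho_i(x)\big)/\lambda$$
is $\omega_Y$-psh on $\tilde U_i$ and equals $\tau$ on $Y_x$. Let $y,y'$ lie in one component of $Y_x$. Let $\sigma$ be given by Lemma 3 at $y'$, and put $t=\frac12e^{-A\tau(y)}$.

By (5), $\phi\le C\tau(y)$ on $B_Y(y,2t)$. The mean value inequality then gives $|\sigma|^2\le Ct^{-2n}e^{C\tau(y)}$ on $B_Y(y,t)$. Since $|\sigma(y')|^2=e^{\tau(y')}$, property (T2) gives $\tau(y')\le C\tau(y)$. The fibre is connected and has a bounded number of components, so the claim follows.

**Step 2: Bergman kernels on $W$.** Put $m=\beta/(A\lambda)$. On each $\tilde U_j$ the function
$$\Psi_j=mw+\beta\psi_E+(m+\beta)\rho_j$$
is psh, because $m\,dd^cw\ge-m\theta-\beta\omega_Y$. For $f\in\mathcal O(U_j)$ put
$$\|f\|_j^2=\int_{\tilde U_j}|f|^2e^{-\Psi_j}d\mu=\int_{\tilde U_j}|f|^2e^{-mw-(m+\beta)\rho_j}d\mu',$$
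and define
$$b_j=\frac1m\Big(\log\sup_{\|f\|_j\le1}|f|^2-(m+\beta)\rho_j\Big)\in PSH\big(\tilde U_j,(1+A\lambda)\theta\big).$$

We claim that $b_l\le b_j+C\lambda$ on $U_l'\cap U_j'$. Let $p$ be a point of this set. On a ball of uniform radius about $p$ we have $\rho_l-\rho_j=2\operatorname{Re}H$ with $H$ holomorphic. Given $f$ with $\|f\|_l\le1$, apply Lemma 2 on $U_j$ to $\tilde f=fe^{-(m+\beta)H}$. Use a cutoff of uniform size that equals $1$ near $p$, and take
$$\xi=|z|^2,\qquad \Psi=\Psi_j+q_0\log|z-p|.$$
We obtain $F$ with $\|F\|_j\le C$. Non-integrability of $|z-p|^{-q_0}$ forces $F(p)=\tilde f(p)$. This proves the claim.

Glue the $b_j$ using cutoffs pulled back from $W$. This gives $b\in PSH(Y,(1+C_3\lambda)\theta)$ with $b_j\le b\le b_j+C\lambda$ over $U_j'$.

Apply (4) with $t=(\lambda\gamma(y))^{B+1}$. Using $w\le h$, $\psi_E\le0$ and temperateness, we find
$$b\le h+C_4\lambda(\Lambda-\log\gamma)\quad\text{on }\{\gamma>0\}.$$
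Put $k=1+(2C_3+C_4)\lambda$ and
$$b'=b+2(C_3+C_4)\lambda\log\gamma-C_4\lambda\Lambda .$$
Since $\log\gamma$ is $\theta/2$-psh, $b'$ is $k\theta$-psh. Since $\log\gamma\le h$, we have $b'\le kh$ everywhere. Hence $b'\le ku\le u$. At our point $x$, where $\gamma(x)\ge\lambda$, this gives
$$b_i(x)\le u(x)+C\lambda\Lambda.\tag{6}$$

**Step 3: a lower bound for $b_i(x)$.** Put $r=\lambda e^{-AN_0\tau_+}$. By Step 1, $\log(1/r)\le C\tau_-$. By (T1) and (5),
$$w\ge w_0:=u(x)+\lambda(\tau_--\Lambda-A)\quad\text{over }\{|z-x|<r\}.$$
Let $q$ be as in (T3). Apply Lemma 2 with $f=1$ and
$$\xi=\kappa\log(r^2+|z-x|^2),\qquad\Psi=\Psi_i+(q+\kappa)\log|z-x| .$$
Use a standard cutoff $\chi$ supported in $\{|z-x|<r\}$ and equal to $1$ on $\{|z-x|\le r/2\}$. We may take $L=C/\kappa$.

On $\operatorname{supp}d\chi$ we have $|z-x|^{-\kappa}e^{-\xi}\le Cr^{-3\kappa}$. Also $mr\le C$. So the right side in Lemma 2 is at most
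$$C\kappa^{-1}r^{-3\kappa}I_q(x)\,e^{-mw_0-(m+\beta)\rho_i(x)}.$$
Because $I_{q+\kappa}(x)=\infty$ and $w\le0$, the resulting function satisfies $F(x)=1$.

The factor $|z-x|^{q+\kappa}e^{\xi}$ is uniformly bounded. Since $\mu'$ is finite, $\|\chi\|_i^2\le Ce^{-mw_0-(m+\beta)\rho_i(x)}$. Together with $I_q(x)\le1/\lambda$, this gives
$$\|F\|_i^2\le C\kappa^{-1}r^{-3\kappa}\lambda^{-1}e^{-mw_0-(m+\beta)\rho_i(x)}.$$
Thus
$$b_i(x)\ge w_0-C\lambda\big(\Lambda+\log(1/\kappa)+\kappa\tau_-\big).$$
Comparing with (6), we obtain
$$\tau_-\le C_5\big(\Lambda+\log(1/\kappa)+\kappa\tau_-\big).$$
Fix a rational $\kappa<1/(2C_5)$. Then $\tau_-\le C\Lambda$, and Step 1 finishes the proof. ∎

### 3.5. Conclusion

By Proposition 6 and (5), there is $N_1\ge1$ such that
$$u\le u(y')+C\lambda\Lambda\quad\text{on }B_Y(y',\lambda^{N_1})\tag{7}$$
whenever $\lambda$ is small, $\pi(y')$ is $\lambda$-tame and $\gamma(y')\ge\lambda$. The function $u$ does not depend on $\lambda$, so we may now vary $\lambda$.

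Let $y\in\pi^{-1}(\overline{U_i''})$ and $0<\delta\le\min(\delta_0,\gamma(y)/2)$, where $\delta_0$ is a small constant. Apply Lemma 1 to $J\circ\pi$ on $\pi^{-1}(\overline{U_i''})$, with a large fixed $a\ge N_1+3$. We get $\lambda\in[\delta^N,\delta]$ and $y'$ such that $d(y,y')\le\lambda^a$ and $\pi(y')$ is $\lambda$-tame. Since $\gamma$ is Hölder and $a$ is large, $\gamma(y')\ge\lambda$.

In a chart with $y\in Y_j'$, let $M(r)$ be the maximum of $u+g_j^0$ on the coordinate ball of radius $r$ about $y$. By (7),
$$M(\lambda^{N_1+1})-M(\lambda^{N_1+2})\le C\lambda\Lambda .$$
As $M$ is convex in $\log r$, its slope in $\log r$ is at most $C\delta$ for $r\le\delta^{N_2}$, where $N_2=N(N_1+2)$. This holds for every smaller $\delta$ as well, so the slope at such $r$ is at most $Cr^{1/N_2}$. We integrate from $r=0$, where $M(0+)=(u+g_j^0)(y)$, and get
$$u\le u(y)+C\delta\quad\text{on }B_Y(y,\delta^{N_2+1}).$$

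Since $\gamma$ is Hölder, we may exchange the two points after increasing the exponent. Now use (Ł) and the fact that $u$ is constant on fibres. This gives $N_3$ such that $|u(x)-u(x')|\le C\delta$ whenever $\delta\le\min(\delta_0,\gamma(x)/8)$ and $d(x,x')\le\delta^{N_3}$. Because $\gamma\le1/2$, replacing $\delta$ by a fixed power of itself removes the constants. Theorem C follows. ∎

## 4. Regularization and Corollary D

Say that a real function $g$ is *$(B,\delta)$-regular* if $|g(x)-g(x')|\le\eta$ whenever $0<\eta\le\delta$ and $d(x,x')\le\eta^B$.

**Proposition 7.** *Let $(V,\omega)$ be a compact Kähler space, and let $\varphi\in PSH(V,\omega)$ with $\varphi\le0$. Assume (a) or (b) of Theorem A. Then there is an $\omega$-psh function $f(x,t)$ on $V\times(-\infty,-2)$ such that $f(\cdot,t)$ is $(B,e^{2t})$-regular and*
$$\max\{\varphi(x),t-1\}\le f(x,t)\le\log\big(Q(x,e^t)+e^t\big).\tag{8}$$
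*In case (a), $B$ is independent of $\varphi$. In case (b), it depends on $\varphi$ only through the Hölder data of $e^\varphi$.*

*Proof.* In case (b), take $f=\max\{\varphi,t\}$ and note that $|f(x,t)-f(x',t)|\le e^{-t}|e^{\varphi(x)}-e^{\varphi(x')}|$.

In case (a) we may assume that $V$ is connected. Put $\tilde Q(x,0)=e^{\varphi(x)}$ and, for $r>0$,
$$\tilde Q(x,r)=\sup_{x'\in V}e^{\varphi(x')}\min\{1,(2-d(x,x')/r)_+\}.$$
Then
$$Q(x,r)\le\tilde Q(x,r)\le Q(x,2r),\qquad|\tilde Q(x,r)-\tilde Q(x',r')|\le\frac{2(d(x,x')+|r-r'|)}{\min(r,r')}.\tag{9}$$

Consider the klt space $W=V\times\mathbb P^1$ with the Kähler form $\omega+dd^c\log(1+|s|^2)$, where $s$ is the affine coordinate. The function $\gamma=|s|/(2\sqrt{1+|s|^2})$ is a weight. By (9), the function
$$h=\log\max\{\gamma,\tilde Q(x,\gamma)\}$$
is temperate, with an exponent independent of $\varphi$.

The envelope $P(h)$ is rotation invariant in $s$, and it dominates $\varphi$ and $\log\gamma$. Put
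$$f(x,t)=P(h)(x,e^t)+\log(1+e^{2t}).$$
This function is $\omega$-psh. For $|s|=e^t$ with $t<-2$ we have $e^{2t}\le\gamma\le e^t/2$. So (8) follows from (9), and regularity follows from Theorem C. ∎

**Proof of Corollary D.** Normalize $\sup\varphi=0$. Let $\pi:Y\to V$ be a resolution as in §3.1, and put $\theta=\pi^*\omega$. Having an $L^p$ density for some $p>1$ does not depend on the resolution, since small negative powers of Jacobians are integrable.

We use the stability estimate of [GZ, §5], which extends those of Kołodziej and [EGZ]. Let $\theta$ be semipositive and big, and let $\varphi$ be bounded and $\theta$-psh, with $(\theta+dd^c\varphi)^n$ of $L^p$ density. Then every bounded $\theta$-psh function $\varphi'\ge\varphi$ satisfies
$$\sup_Y(\varphi'-\varphi)\le C\|\varphi'-\varphi\|_{L^1(Y)}^{a}.$$
Here $a=a(n,p)>0$, and $C$ depends on $\varphi'$ only through $\|\varphi'\|_\infty$.

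Take $\varphi'=f(\cdot,t)$ and put $r=e^t$. By (8), $\varphi\le\varphi'\le\log Q(\cdot,r)+Cr$.

Put $s=Cr^{1/k_0}$. The $s$-neighbourhood of the exceptional set has volume $O(s)$. For $y$ outside it, (Ł) gives $\log Q(\pi y,r)\le\sup_{B_Y(y,3s)}\varphi$.

For a bounded psh function, the supremum over a ball of radius $O(s)$ exceeds the mean over the concentric ball of radius $\sqrt s$ by at most $O(\sqrt s)$. By Fubini's theorem, that mean is within $O(\sqrt s)$ of the function in $L^1_{loc}$. Hence $\|\varphi'-\varphi\|_{L^1(Y)}\le C\sqrt s$.

Stability now gives $0\le f(\cdot,t)-\varphi\le Cr^{a'}$ for some $a'>0$. Therefore
$$|\varphi(x)-\varphi(x')|\le Cr^{a'}+r^2\quad\text{whenever } d(x,x')\le r^{2B}.$$
So $\varphi$ is Hölder continuous.

A Kähler–Einstein potential of a klt pair is bounded, and its Monge–Ampère measure is comparable to the measure $\mu$ of §3.1; see [EGZ]. Since all $a_j>-1$, this measure has an $L^p$ density for some $p>1$. ∎

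## 5. Proof of Theorem A

We first extend regular functions to thin tubes. The next lemma is a quantitative form of Richberg's argument. The passage between strata uses logarithmic poles, as in [DP, CT].

**Lemma 8.** *Given an analytic set $Z\subsetneq X$ and $B\ge1$, there is $N$ such that the following holds for small $\delta$. Let $I$ be an open interval. Let $f(x,t)$ be $\omega$-psh on $Z\times I$, with each $f(\cdot,t)$ $(B,\delta)$-regular. Then there is a $(1+\delta)\omega$-psh function $H$ on $\{d_Z<\delta^N\}\times I$ such that*
$$|H(x,t)-f(x',t)|\le\delta\quad\text{whenever }x'\in Z,\ d(x,x')<\delta^N .$$

*Proof.* We use induction on $\dim Z$ and omit $t$ from the notation. Put $\eta=\delta^2$ and $Z'=\operatorname{Sing}Z$. If $Z'$ is empty, set $d_{Z'}=1$.

**Away from $Z'$.** Fix $p\ge1$. There is $k$ such that, with $\rho=\eta^k$, each $x_0\in Z$ with $d_{Z'}(x_0)\ge\eta^p/2$ admits a $C$-Lipschitz holomorphic map $B(x_0,5\rho)\to Z$ that is the identity on $Z$.

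Indeed, in coordinates $Z$ is a $1$-Lipschitz graph over $T_{x_0}Z$ up to some radius. This radius is definable in $x_0$ and locally bounded below on $Z\setminus Z'$. It is therefore at least a constant times a power of $d_{Z'}(x_0)$, and we project onto the graph.

Cover the set of these points $x_0$ by finitely many balls $B(x_j,\rho)$ centred in it. Let $r_j$ be the corresponding maps, and let $g_j$ be uniformly Lipschitz local potentials of $\omega$. The functions
$$f_j=(f+g_j)\circ r_j-g_j$$
are $\omega$-psh on $B(x_j,4\rho)\times I$. If $N_p$ is large, regularity gives $|f_j(x)-f(x')|\le\eta^2\rho^2$ for all $x'\in Z$ with $d(x,x')<\eta^{N_p}$.

Glue with cutoffs that equal $1$ on $B(x_j,2\rho)$ and have Hessian $O(\rho^{-2})$. We get a $(1+\eta)\omega$-psh function $H_1$ on $\{d_Z<\eta^{N_p},\ d_{Z'}>\eta^p\}\times I$. It satisfies $|H_1(x)-f(x')|\le\eta$ for the same $x'$. If $Z'=\emptyset$ we are done.

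**Near $Z'$.** Apply the induction hypothesis to $Z'$ with $\eta$ in place of $\delta$. It gives a function $H'$ and an exponent $N'$. Put $p_0=N'+B+1$. By regularity,
$$|H'(x)-f(x')|\le2\eta\quad\text{if }d_{Z'}(x)<2\eta^{p_0},\ x'\in Z,\ d(x,x')\le\eta^{p_0}.$$

Let $L=\log(1/\eta)$. By (3), there is $C_1$ with $\psi_{Z'}\ge-C_1L$ on $\{d_{Z'}\ge\eta^{p_0}\}$. Fix $p>p_0$ so that $\psi_{Z'}\le-(C_1+1)L$ on $\{d_{Z'}\le2\eta^p\}$. Take $H_1$ for this $p$, with $N_p\ge p$, and put
$$H_2=H_1+\eta\big(\psi_{Z'}+(C_1+\tfrac12)L\big).$$

For $L>6$, inside the tube $\{d_Z<\eta^{N_p}\}$, we have:

- $H_2>H'$ where $\eta^{p_0}\le d_{Z'}<2\eta^{p_0}$;
- $H_2<H'$ where $\eta^p<d_{Z'}\le2\eta^p$.

Let $H$ equal $H'$ for $d_{Z'}\le\eta^p$, equal $H_2$ for $d_{Z'}\ge\eta^{p_0}$, and equal $\max(H',H_2)$ in between. Then $H$ is $(1+2\eta)\omega$-psh, and $|H(x)-f(x')|\le C\eta L\le\delta$. ∎

**Proof of Theorem A.** Let $f$ be given by Proposition 7.

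**Step 1: extending the family.** For each large integer $j$, apply Lemma 8 with $Z=V$, $I=(-j-1,-j+1)$ and $\delta=e^{-3j}$. Divide the result by $1+\delta$. Since $|f|\le j+2$ there, we get $\omega$-psh functions $H_j$ with
$$|H_j(x,t)-f(x',t)|\le e^{-2j}\quad\text{for }x'\in V,\ d(x,x')<e^{-3jN}.$$

Take $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-2/3,2/3]$. Fix $t_0\ll0$. On $\Omega=\{t<t_0,\ d_V(x)<e^{4Nt}\}$ put
$$H(x,t)=e^t+\max_{j:\,|t+j|<1}\big(H_j(x,t)+10e^{-2j}\chi(t+j)\big).$$
Near an end of its interval, each term is dominated by a neighbouring one, because $1+e^2<10$. Moreover $e^t+10e^{-2j}\chi(t+j)$ is convex for large $j$. So $H$ is $\omega$-psh on $\Omega$. For $t_0$ negative enough,
$$f(x',t)\le H(x,t)\le f(x',t)+2e^t<1\quad\text{if }x'\in V,\ d(x,x')<e^{4Nt}.\tag{10}$$

**Step 2: eliminating $t$.** By (3), choose $K>0$ so that $\psi_V-Kt>1$ whenever $t<t_0$ and $d_V\ge\frac12e^{4Nt}$. Let $G=\max\{H,\psi_V-Kt\}$ on $\Omega$, and let $G=\psi_V-Kt$ elsewhere. Then $G$ is $\omega$-psh on $X\times(-\infty,t_0)$. By the minimum principle,
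$$\Phi_0=\inf_{t<t_0}G(\cdot,t)\in PSH(X,\omega).$$
By (8), (10) and upper semicontinuity of $\varphi$, we have $\Phi_0|_V=\varphi$.

Let $x\notin V$ and put $D=d_V(x)$. For each $t$, either $G(x,t)>1$ or $2D<e^{4Nt}$. In the second case, (10) gives $G(x,t)\ge\log Q(x,2D)$. Hence $e^{\Phi_0(x)}\ge Q(x,2D)$.

Put $\varepsilon=\min\{c/(K+1),1/(8N)\}$, with $c$ from (3), and take $t=\varepsilon\log D$. Suppose first that $t<t_0$. Then $\psi_V(x)-Kt\le t$ and $D<e^{4Nt}$. Applying (10) and (8) at a nearest point of $V$ gives
$$e^{\Phi_0(x)}\le Q(x,2D^\varepsilon)+C_6D^\varepsilon.\tag{11}$$
If $t\ge t_0$, then $D$ is bounded below and $\Phi_0\le G(\cdot,t_0-1)\le C$. So (11) holds for all $x\notin V$, for a large constant $C_6\ge1$.

**Step 3: regularity off $V$.** The definition of $\tilde Q$ and the estimates (9) make sense for $x\in X$ and $r>0$. Put
$$h=\log\big(\tilde Q(\cdot,2d_V^\varepsilon)+C_6d_V^\varepsilon\big),\qquad C_7=\log(1+C_6).$$
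Then $h$ is upper semicontinuous, $h|_V=\varphi$, $h\ge\Phi_0$, and $\psi_V\le h\le C_7$.

By (3) and (9), $h-C_7$ is temperate for the weight $\gamma=e^{\psi_V-C_7}$, with a uniform exponent. Let $\Phi=P(h)$. The inequalities $\Phi_0\le\Phi\le h$ give $\Phi|_V=\varphi$ and (1). Also $\Phi\ge\psi_V$, so $\Phi$ is finite off $V$.

By (3), $\gamma\ge(d_V/2)^C$. So Theorem C, applied on $X$, gives (2) after decreasing $\varepsilon$. Decreasing $\varepsilon$ preserves (1). ∎

**The consequences.** For consequence 1, let $r=d(x,x')$. If one of the two points has $d_V\ge2r^\varepsilon$, use (2). Otherwise, by (1), both values of $e^\Phi$ lie between the infimum and the supremum of $e^\varphi$ on $V\cap B(x,Cr^{\varepsilon^2})$, up to an error $Cr^{\varepsilon^2}$.

Consequence 2 follows from (1) and $d_V\le d(\cdot,p)$.

For consequence 3, if $\varphi\in PSH(V,(1-\eta)\omega)$ with $0<\eta<1$, apply the theorem to the Kähler form $(1-\eta)\omega$.

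**Remark.** The exponent $\varepsilon$ cannot be universal, even for smooth $V$. Let $V\subset\mathbb P^2$ be a smooth curve of degree $k$, and scale $\omega$ so that the largest possible Lelong number on $\mathbb P^2$ is $1/k$. Some $\varphi\in PSH(V,\omega)$ has Lelong number $1$ at a point. Consequence 2 then forces $\varepsilon\le1/k$.

## 6. Proof of Theorem B

Normalize $-b\le\varphi\le0$, where $b=\operatorname{osc}\varphi$. Since $V$ is smooth, rescaling $\psi_V$ and adding a constant gives a quasi-psh function $\ell$, smooth off $V$, with
$$\log d_V\le\ell\le\log d_V+C,\qquad|\nabla\ell|\le C/d_V .$$

Cover $V$ by finitely many open sets $U_i'\Subset U_i$ of $X$. We require that near $\overline{U_i}$ there are a potential $g_i$ of $\omega$ and coordinates $(z',z'')$ with $V=\{z''=0\}$. Let $0\le\chi_i\le1$ be cutoffs supported in $U_i$ and equal to $1$ on $U_i'$. For $t<t_0\ll0$ put
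$$M_i(x,t)=\max_{|\xi-z'(x)|\le e^t}(\varphi+g_i)(\xi,0)-g_i(x)+2C_0e^t .$$
This function is $\omega$-psh, and is convex and increasing in $t$.

We choose $C_0$ so that $|g_i(\xi,0)-g_i(x)|\le C_0e^t$ in this maximum whenever $e^t\ge d_V(x)$. For such $t$, the value $M_i(x,t)$ exceeds the maximum of $\varphi$ on the ball by between $C_0e^t$ and $3C_0e^t$. Hence, for a large constant $C_1$ and all small $e^t\ge d_V(x)$,
$$0\le M_i(x,t)-\varphi(z'(x),0)\le C\varpi(e^t),\qquad M_i(x,t)\le M_j(x,t+C_1)\ \text{ on }U_i\cap U_j.\tag{12}$$

Put $\ell_i=\ell+C_1\chi_i$. Choose $K$ so that $\ell/K$ and all the $\ell_i/K$ are $\omega$-psh. By the minimum principle,
$$\Phi_i(x)=\inf_{t<t_0}\max\Big\{M_i(x,t),\ 1+\frac{\ell_i(x)-t}{K}\Big\}$$
is $\omega$-psh on $U_i$. It equals $\varphi$ on $V\cap U_i$.

Let $x\notin V$ lie in a thin tube $T$ around $V$, whose width depends on $b$, and put $D=d_V(x)$. At $t=\ell_i(x)$ the second entry of the maximum is the larger one. At $t=\ell_i(x)+K(b+1)$ the first entry is at least the second. So the entries are equal at some $t_i(x)$ in between, and their common value is $\Phi_i(x)$. In particular $D\le e^{t_i(x)}\le CD$.

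Suppose $\chi_i(x)=0$ and $\chi_j(x)=1$. Testing the infimum for $\Phi_i(x)$ at $t=t_j(x)-C_1$ and using (12) gives $\Phi_i(x)\le\Phi_j(x)$. Therefore $\Phi_0=\max_i\Phi_i$ is $\omega$-psh on $T$, with no loss of positivity. By (12), for a nearest point $x^*\in V$,
$$|\Phi_0(x)-\varphi(x^*)|\le C\varpi(D).\tag{13}$$

By convexity and (12), the slope of $M_i(x,\cdot)$ is at most $C\varpi(D)$ on $(-\infty,t_i(x)+1]$. Let $s=d(x,x')$ be much smaller than $D$. Test the infimum for $\Phi_i(x')$ at $t=t_i(x)+\ell_i(x')-\ell_i(x)$. The second entry is then $\Phi_i(x)$. In the first entry, moving the centre of the ball is dominated by increasing its radius by $Cs$. Thus
$$\Phi_i(x')\le M_i\big(x,t_i(x)+Cs/D\big)+Cs\le\Phi_i(x)+C\varpi(D)\,s/D .$$
Hence $\Phi_0$ is locally Lipschitz on $T\setminus V$, with
$$|\nabla\Phi_0|\le C\varpi(d_V)/d_V.\tag{14}$$

Choose $C_2$ so that $\ell/K+C_2>\Phi_0$ near $\partial T$. Put $\Phi=\max\{\Phi_0,\ell/K+C_2\}$ on $T$, and $\Phi=\ell/K+C_2$ elsewhere. This is an $\omega$-psh extension of $\varphi$. Since $\Phi_0\ge-b$, we have $\Phi=\Phi_0$ on a fixed smaller tube. So $\Phi$ satisfies (13) and (14) on $X\setminus V$.

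Finally let $x,x'\in X$ and $s=d(x,x')$. If $s\le d_V(x)/C$, use (14) and the fact that $\varpi(r)/r$ is nonincreasing. Otherwise use (13) at both points, together with the modulus of $\varphi$. In both cases $|\Phi(x)-\Phi(x')|\le C\varpi(s)$. ∎
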